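# The Beavers–Joseph–Saffman law for random porous media with curved interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Stokes flow past and through a porous body, cut from a stationary random packing of balls of size $\varepsilon$ along a smooth surface. In every dimension $d\ge2$ we derive the Beavers–Joseph–Saffman slip law, Darcy's law in the body, and the pressure jump across the interface. The slip law holds with error $O(\varepsilon^{3/2-\gamma})$ for every $\gamma>0$, and the exponent $3/2$ cannot be improved.

## 1. Introduction

### 1.1 Previous results

Beavers and Joseph [BJ] observed that a viscous fluid slips along a porous bed. Saffman [Sa] argued formally, for a statistical model of the medium, that the slip velocity is proportional to the shear. The known rigorous results assume periodicity.

- Jäger and Mikelić [JM] proved Saffman's law with $L^2$ error $O(\varepsilon^{3/2})$. Their bed is two-dimensional and periodic, with a flat interface aligned with the lattice.
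- Marciniak-Czochra and Mikelić [MM] treated general forces in that geometry. They also derived Darcy's law in the bed and a jump of the pressure at the interface.
- Dobberschütz [Do] treated curved interfaces obtained by bending the periodic medium together with the interface. As he explains, these proofs rely on exponential decay of boundary layers, which is lost when a fixed medium is cut by a curved surface.

For random media, Beliaev and Kozlov [BK] derived Darcy's law without an interface. Slip laws for *impermeable* random rough walls are due to Basson and Gérard-Varet [BG], Gérard-Varet [GV], and Higaki, Lu and Zhuge [HLZ]. To my knowledge, neither the slip law nor the pressure jump has been proved for a random porous bed, even a flat one.

### 1.2 Setting

Fix $d\ge2$, $\rho\in(0,\frac12)$ and $R_0\ge1$. Let $\mathcal X$ be the set of $X\subset\mathbb R^d$ whose points are at mutual distance at least $1$ and which meet every ball of radius $R_0$. Let $\mathbb P$ be a translation-invariant probability measure on $\mathcal X$, and write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm.

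For a random variable $Y$, let $\operatorname{osc}_BY(X)$ be its oscillation over the $X'\in\mathcal X$ that agree with $X$ outside $B$. We assume a multiscale spectral gap inequality in moment form: for all bounded $Y$ and $2\le q<\infty$,
$$\|Y-\mathbb EY\|_q\le C_q\sup_{\ell\ge1}\ \ell^{-2d-1}\Big\|\Big(\int_{\mathbb R^d}(\operatorname{osc}_{B_\ell(z)}Y)^2\,dz\Big)^{1/2}\Big\|_q. \tag{SG}$$
The random parking process (random sequential adsorption at saturation) satisfies these assumptions, by [DG1, Prop. 3.3] and [DG2, Prop. 1.10(ii)].

Let $G\Subset\Omega$ be bounded smooth open sets with $F=\Omega\setminus\overline G$ connected. Put $\Gamma=\partial G$, and let $\nu$ be the unit normal pointing into $F$. The solid is
$$S_\varepsilon=\bigcup\big\{\overline B_{\varepsilon\rho}(\varepsilon z):z\in X,\ \operatorname{dist}(\varepsilon z,G^c)>2\varepsilon\big\}.$$
For $f\in C^\infty(\overline\Omega)^d$ we solve
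$$-\Delta u_\varepsilon+\nabla p_\varepsilon=f,\quad \operatorname{div}u_\varepsilon=0\ \text{ in }\Omega\setminus S_\varepsilon,\qquad u_\varepsilon=0\ \text{ on }S_\varepsilon\cup\partial\Omega.$$
The pressure is extended into each grain by its mean over $B_{\varepsilon/2}(\varepsilon z)\setminus S_\varepsilon$.

Let $(u_0,p_0)$ solve the same system in $F$ with $u_0=0$ on $\partial F$. The wall shear $\tau_0=\partial_\nu u_0|_\Gamma$ is tangential. Both pressures are normalized to have mean zero on a fixed ball compactly contained in $F$. Throughout, $\varepsilon$ is small.

### 1.3 Results

**Theorem A.** There exist a symmetric positive definite matrix $K$ and, for each unit vector $\nu$, a symmetric positive definite map $M(\nu)$ of $\nu^\perp$ and a vector $N(\nu)\in\nu^\perp$. They depend only on $\mathbb P$ and $\rho$, the maps $M$ and $N$ are Hölder continuous, and the following hold for all $\gamma>0$ and $q<\infty$.

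**(i) Slip law.** Let $u_\varepsilon^{\rm BJ}$ solve the Stokes system in $F$ with force $f$, with $u^{\rm BJ}_\varepsilon=0$ on $\partial\Omega$ and
$$u^{\rm BJ}_\varepsilon=\varepsilon M(\nu)\big(2D(u^{\rm BJ}_\varepsilon)\nu\big)_{\tan}\quad\text{on }\Gamma,$$
where $D$ is the symmetric gradient. Then
$$\big\|\,\|u_\varepsilon-u^{\rm BJ}_\varepsilon\|_{L^2(F)}\big\|_q\le C\varepsilon^{3/2-\gamma}.$$

**(ii) Fluctuations and optimality.** For $x\in F$,
$$\|u_\varepsilon(x)-\mathbb Eu_\varepsilon(x)\|_q\le C\varepsilon\big(1+\operatorname{dist}(x,\Gamma)/\varepsilon\big)^{-(d-1)/2}.$$
If $\tau_0\not\equiv0$, there is $c>0$ such that $\mathbb E\|u_\varepsilon-V\|^2_{L^2(F)}\ge c\varepsilon^3$ for every deterministic field $V$.

**(iii) Darcy's law and pressure jump.** Let $p_D\in C(\overline G)$ solve
$$\operatorname{div}K(f-\nabla p_D)=0\ \text{ in }G,\qquad p_D=p_0+N(\nu)\cdot\tau_0\ \text{ on }\Gamma.$$
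Then, in probability, $\|p_\varepsilon-p_D\|_{L^2(G)}\to0$ and $\int\varepsilon^{-2}u_\varepsilon\cdot\psi\to\int K(f-\nabla p_D)\cdot\psi$ for every $\psi\in L^2(G)^d$ with compact support in $G$.

The proof rests on a deterministic estimate.

**Theorem B.** Uniformly in $X\in\mathcal X$, $\varepsilon$ and $x$,
$$\varepsilon^{-d}\int_{B_\varepsilon(x)\cap\Omega}|\nabla u_\varepsilon|^2\le C,\qquad \|u_\varepsilon-u_0\|_{L^\infty(F)}\le C\varepsilon.$$

The results concern separated grains and a body that does not touch the outer wall. We do not decide whether the loss $\varepsilon^{-\gamma}$ in (i) can be removed.

### 1.4 Method

We follow the scheme of [HLZ]. A deterministic large-scale Lipschitz estimate and a Green's function bound control the response to a local change of the solid, and a functional inequality turns this into concentration.

A permeable wall brings two new difficulties. First, the bed carries Darcy flows that decay only algebraically. We control them through the pressure, whose blow-down limits solve scalar elliptic equations for *every* sequence of configurations. De Giorgi–Nash theory and an approximate maximum principle then give Theorem B.

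Second, the curved and flat beds contain different grains. We treat the grains between $\Gamma$ and its tangent plane as sparse random defects.

We also use the compactness method of Avellaneda and Lin [AL], applied to periodic Darcy flow by Shen [Sh], and the idea of a random minimal scale [AS].

## 2. Preliminaries

Implicit constants may depend on the data above and on the exponents $\gamma,q$. They never depend on $X$ or $\varepsilon$. Unless $\gamma$ is specified, estimates containing it hold for every small $\gamma>0$. We write $\langle y\rangle=1+|y|$ and
$$[h](y)=\|h\|_{L^2(B_1(y))}.$$
The symbol $[h]_*(y)$ denotes the same norm on a ball of large fixed radius, which may increase from line to line.

We use standard interior and boundary regularity for the Stokes system, and two global estimates. If $w$ solves the homogeneous Stokes system in $F$, then
$$\|w\|_{L^\infty(F)}\lesssim\|w\|_{L^\infty(\partial F)},\tag{S1}$$
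$$\|w\|_{L^2(F)}+\sup_{x\in F}\operatorname{dist}(x,\partial F)^{\frac{d-1}2}|w(x)|\lesssim\|w\|_{L^2(\partial F)}.\tag{S2}$$
The first is the maximum modulus theorem [MR]. The second follows from the $L^2$ bound for the nontangential maximal function [FKV, MW].

**Pore units.** We write $G^\varepsilon=G/\varepsilon$, and similarly for other sets. We put $u(y)=u_\varepsilon(\varepsilon y)/\varepsilon$ and $p(y)=p_\varepsilon(\varepsilon y)$, so the force is $\varepsilon f(\varepsilon y)$. The same rescaling of $(u_0,p_0)$, extended by zero, is $(u^0,p^0)$.

A *bed* $H$ is a half-space ($r_H=\infty$), or an open set satisfying the interior and exterior ball conditions with a large radius $r_H$. Put
$$\delta(y)=1+\operatorname{dist}(y,\partial H),\qquad Z=\{z\in X:\operatorname{dist}(z,H^c)>2\}.$$
The *grains* are the balls $\overline B_\rho(z)$, $z\in Z$. A *solution with force $g$* is a divergence-free $u\in H^1_{\rm loc}$ that vanishes on the grains and satisfies $\int\nabla u:\nabla\varphi=\int g\cdot\varphi$ for all compactly supported $\varphi$ of the same kind.

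**Restriction and pressure.** We use Tartar's restriction operator $\mathcal R$ [Ta]. Let $B^z=B_{1/2}(z)$ for $z\in Z$. Define $\mathcal R\varphi=\varphi$ outside these balls and $\mathcal R\varphi=0$ on the grains. In each remaining annulus, subtract from $\varphi$ the Stokes solution with constant divergence that equals $\varphi$ on the inner sphere and $0$ on the outer one.

Then $\mathcal R$ is bounded on each $H^1(B^z)$ and from $C^3$ to Lipschitz functions. It preserves the divergence-free condition, and it acts trivially in $B^z$ if $\varphi$ vanishes on that grain. De Rham's theorem gives a pressure $p$ with
$$\int p\operatorname{div}\varphi=\int\nabla u:\nabla\mathcal R\varphi-\int g\cdot\mathcal R\varphi \tag{2.1}$$
for all test fields supported at distance more than $1$ from the boundary of the domain of $u$. This is the usual pressure, extended as in §1.2.

Let $\bar p=\eta*p$, where $\eta$ is a fixed radial mollifier supported in $B_{1/2}$. Nečas' inequality on $B_2(y)$ and (2.1) give
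$$|\nabla\bar p|+[p-\bar p]\lesssim[\nabla u]_*+[g]_*.\tag{2.2}$$
Any $\varphi$ vanishing on the grains satisfies the Poincaré inequality
$$[\varphi](y)\lesssim[\nabla\varphi]_*(y)\qquad\text{if }\operatorname{dist}(y,H)\lesssim1.\tag{2.3}$$

**Energy identities.** Let $\chi\ge0$ be a cutoff and $c$ a constant. Testing with $\chi u$ and $\chi^2u$ gives
$$\int\chi|\nabla u|^2=\int p\,u\cdot\nabla\chi-u\cdot(\nabla u\,\nabla\chi)+\chi g\cdot u,\tag{2.4}$$
$$\int|\nabla(\chi u)|^2=\int|\nabla\chi|^2|u|^2+2(p-c)\chi u\cdot\nabla\chi+\chi^2g\cdot u.\tag{2.5}$$
By (2.3), $\|\chi u\|_{L^2(H)}\lesssim\|\nabla(\chi u)\|_{L^2}$. Hence
$$\int|\nabla(\chi u)|^2\lesssim\int|\nabla\chi|^2|u|^2+\int_H\big(|\nabla\chi|^2|p-c|^2+\chi^2|g|^2\big)+\int_{H^c}\big(|\nabla\chi||p-c|+\chi|g|\big)\chi|u|.\tag{2.6}$$

## 3. Compactness

### 3.1 Permeability and good scales

Let $\Phi$ be a bounded *local* function of $X$, meaning that it depends only on $X$ in a bounded set. For $\chi\in C_c(\mathbb R^d)$ and $r\ge1$, the variable $\int\chi(x)\Phi(X-rx)\,dx$ has oscillation $\lesssim(\ell/r)^d$ on $B_\ell(z)$. The oscillation vanishes unless $|z|\lesssim r+\ell$. So (SG) gives
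$$\Big\|\int\chi(x)\big(\Phi(X-rx)-\mathbb E\Phi\big)dx\Big\|_q\lesssim r^{-d/2}.\tag{3.1}$$
In particular $\mathbb P$ is ergodic.

Let $\mathcal H^1$ be the space of stationary fields $\Psi(y)=\Psi(X-y)$ with $\mathbb E(|\Psi|^2+|\nabla\Psi|^2)<\infty$. Mollifications of bounded local fields, which we call *smooth local* fields, are dense in it. Let $\mathcal V\subset\mathcal H^1$ consist of the divergence-free fields vanishing on $\overline B_\rho(z)$ for all $z\in X$. In this subsection $\mathcal R$ refers to all of $X$.

The fields $\mathcal R(\xi+\operatorname{div}A)$, with $\xi\in\mathbb R^d$ and $A$ antisymmetric and smooth local, are dense in $\mathcal V$. Indeed, let $\Psi\in\mathcal V$. By the spectral theorem and ergodicity, $-\Delta(\lambda-\Delta)^{-1}\Psi\to\Psi-\mathbb E\Psi$ in $\mathcal H^1$ as $\lambda\downarrow0$. This field is the divergence of the antisymmetric field $(\lambda-\Delta)^{-1}(\partial_i\Psi_j-\partial_j\Psi_i)$. Approximate the latter, with two derivatives, by smooth local fields, and apply $\mathcal R$, which fixes $\Psi$.

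By (2.3), there is a unique $\phi_\xi\in\mathcal V$ with $\mathbb E[\nabla\phi_\xi:\nabla\Psi]=\xi\cdot\mathbb E\Psi$ for all $\Psi\in\mathcal V$. As in [BK], set $K\xi=\mathbb E\phi_\xi$. This matrix is symmetric. It is positive definite because $\mathbb E\mathcal R\xi=\xi$.

Fix countable dense families of the above local fields in $\mathcal H^1$ and in $\mathcal V$. Let $\mathcal A$ be the algebra over $\mathbb Q$ generated by their components, their first derivatives, the constant $1$ and the indicator of the solid. Enumerate as $(\Phi_j,\chi_j)$ the pairs formed from $\mathcal A$ and a countable dense subset of $C_c(\mathbb R^d)$.

Call $(X,r)$ *$n$-good* if $r\ge n$ and the integral in (3.1) has modulus at most $1/n$ for the first $n$ pairs. By (3.1),
$$\mathbb P\big((X,r)\text{ is not $n$-good}\big)\le C_{n,k}\,r^{-k}\quad\text{for every }k.\tag{3.2}$$
A sequence $(X_k,r_k)$ is *typical* if, for each $n$, it is eventually $n$-good. Along a typical sequence, $\Phi(X_k-r_k\,\cdot)\rightharpoonup\mathbb E\Phi$ for all $\Phi\in\mathcal A$.

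### 3.2 Blow-down limits

**Lemma 1.** Let $r_k\to\infty$ and $X_k\in\mathcal X$. Let $(u_k,p_k)$ be solutions in $r_kO\subset H_k$ with forces $g_k$, where $g_k(r_k\cdot)\to g$ in $L^2_{\rm loc}(O)$. Suppose that $(\nabla u_k)(r_k\cdot)$ and $r_k^{-1}\bar p_k(r_k\cdot)$ are bounded in $L^2_{\rm loc}(O)$. Then, along a subsequence,
$$u_k(r_k\cdot)\rightharpoonup U,\qquad r_k^{-1}p_k(r_k\cdot)\to P,\qquad r_k^{-1}\bar p_k(r_k\cdot)\to P$$
in $L^2_{\rm loc}$, with $\operatorname{div}U=0$ and $P\in H^1_{\rm loc}$. Moreover:

(a) If $g=0$, then $|\nabla u_k|^2(r_k\cdot)\rightharpoonup-U\cdot\nabla P$ as measures. Also $U=-A\nabla P$, where $A$ is measurable, bounded and elliptic, with constants depending only on $d,\rho,R_0$.

(b) If the sequence is typical, then $U=K(g-\nabla P)$.

*Proof.* The convergences follow from (2.2), (2.3) and Rellich's theorem.

(a) Let $\mu$ be a limit of the energy measures. Using (2.4) with $\chi(\cdot/r_k)$ gives $\int\chi\,d\mu=\int PU\cdot\nabla\chi=-\int\chi\,U\cdot\nabla P$. By (2.2), (2.3) and lower semicontinuity,
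$$|U|^2+|\nabla P|^2\lesssim-U\cdot\nabla P.$$
Where $\nabla P\ne0$, put $e=\nabla P/|\nabla P|$ and write $-U/|\nabla P|=\lambda e+b$ with $b\perp e$. Then $A=\lambda I+b\otimes e-e\otimes b$ works. Elsewhere take $A=I$.

(b) We use two-scale convergence, as in [ZP]. Since $\mathcal A$ is an algebra, the $L^2(dx)$ norm of a finite sum $\sum\chi_i(x)\Phi_i(X_k-r_kx)$ converges to the $L^2(dx\otimes\mathbb P)$ norm of $\sum\chi_i\Phi_i$. Tested against such sums, $u_k(r_k\cdot)$ and $(\nabla u_k)(r_k\cdot)$ therefore have subsequential limits $\mathbf u$ and $\mathbf G$ in $L^2_{\rm loc}(O;L^2(\mathbb P))$.

Integrating by parts against $\chi(y/r_k)\Psi(y)$, with $\Psi$ smooth local, shows that $\mathbf u(x)\in\mathcal H^1$ with gradient $\mathbf G(x)$. The two constraints pass to the limit, so $\mathbf u(x)\in\mathcal V$.

Now test the equation with $\chi(y/r_k)\Psi(y)$, where $\Psi$ is in the dense family of $\mathcal V$. The limit is
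$$\int\chi\,\mathbb E[\mathbf G:\nabla\Psi]=\int(P\nabla\chi+\chi g)\cdot\mathbb E\Psi.$$
Thus $\mathbf u=\phi_{g-\nabla P}$ and $U=\mathbb E\mathbf u=K(g-\nabla P)$. ∎

Fix $\alpha\in(0,\frac13)$ such that $3\alpha$ is a De Giorgi–Nash exponent for the matrices in (a). We require this both in the interior and at a flat boundary with zero Dirichlet data [GT, Ch. 8].

**Lemma 2.** Let $u$ be a solution without force in $B_r(y)$, where $r\lesssim r_H$. The ball may meet $\partial H$. Put $E(s)=\int_{B_s(y)}|\nabla u|^2$. For $1\le s\le r$:

(a) $E(s)\lesssim(s/r)^{d-2+4\alpha}E(r)$.

(b) $E(s)\le\mathcal D_\gamma(X-y)\,(s/r)^{d-\gamma}E(r)$, where the random variable $\mathcal D_\gamma\ge1$ has all moments and does not depend on $H$.

*Proof.* Take $y=0$. Consider a sequence of such solutions with $r_k\to\infty$, $r_k/r_{H_k}\to0$ and $E_k(r_k)=r_k^d$. Along a subsequence, $|\nabla u_k|^2(r_k\cdot)\rightharpoonup\mu$, and $H_k'=H_k/r_k$ converges to a set $H_\infty$ that is empty, a half-space, or $\mathbb R^d$. We claim that for $\theta\le\frac18$,
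$$\mu(\overline B_\theta)\le C\theta^{d-2+6\alpha},\qquad\text{and}\qquad\mu(\overline B_\theta)\le C\theta^d\ \text{ if the sequence is typical}.\tag{3.3}$$

If $\partial H_\infty$ misses $B_{1/2}$, this follows from Stokes regularity or from Lemma 1.

Otherwise the sets $B_{7/8}\setminus\overline{H_k'}$ are uniformly Lipschitz. After subtracting constants, $p_k(r_k\cdot)$ is bounded in $L^2$ on them, by Nečas' inequality. By (2.2) and (2.3) we may then assume that in $B_{3/4}$:

- $r_k^{-1}u_k(r_k\cdot)\to\hat u$ weakly in $H^1$ and strongly in $L^2$, with $\hat u=0$ in $H_\infty$;
- $r_k^{-1}p_k(r_k\cdot)\to P\in H^1$ strongly in $L^2$, with $P=0$ outside $H_\infty$;
- $p_k(r_k\cdot)1_{(H_k')^c}\rightharpoonup\hat p$ and $u_k(r_k\cdot)1_{H'_k}\rightharpoonup U$ in $L^2$.

The pair $(\hat u,\hat p)$ solves the Stokes system outside $H_\infty$, with no slip on $\partial H_\infty$. Inside $H_\infty$, Lemma 1 applies to $(U,P)$.

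On each side of the interface, the pressure term in (2.4) is a product of a strongly and a weakly convergent factor. Therefore
$$\int\chi\,d\mu=\int_{H_\infty^c}\big(\hat p\,\hat u\cdot\nabla\chi-\hat u\cdot(\nabla\hat u\,\nabla\chi)\big)+\int_{H_\infty}PU\cdot\nabla\chi=\int\chi|\nabla\hat u|^2-\int_{H_\infty}\chi\,U\cdot\nabla P.$$
No boundary terms appear, because $\hat u$ and $P$ both vanish on $\partial H_\infty$.

Stokes regularity bounds the first density. De Giorgi–Nash and Caccioppoli's inequality control the second. For typical sequences, $P$ solves an equation with constant coefficients. This proves (3.3).

Fix $\theta$ small. By contradiction, (3.3) yields an $n$ such that $E(\theta r)\le\theta^{d-2+4\alpha}E(r)$ whenever $n\le r\le r_H/n$. Iterating gives (a).

Likewise, for suitable $\theta$ and $n$, we have $E(\theta r)\le\theta^{d-\gamma}E(r)$ whenever $(X,r)$ is $n$-good and $r\le r_H/n$. Let $r_*$ be the least $\theta^{-j}$ such that $(X,\theta^{-i})$ is $n$-good for all $i\ge j$. It has all moments by (3.2). Iterating gives (b) with $\mathcal D_\gamma=Cr_*^d$. ∎

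**Lemma 3.** Let $(u,p)$ be a solution in $B_{2r}(y)\subset H$, with $r$ large, force $g$, and $[\nabla u]\le m$. Put
$$\Theta=\sup_{B_r(y)}\bar p-\inf_{B_r(y)}\bar p+\frac mr+r\|g\|_\infty.$$
Then $\int_{B_{r/2}(y)}|\nabla u|^2\lesssim r^{d-2}\Theta^2$. On $B_{r/8}(y)$, both $[\nabla u]$ and the $C^\alpha$ seminorm of $\bar p$ are $\lesssim r^{-\alpha}\Theta$.

*Proof.* By (2.6), (2.2) and (2.3), the mean of $|\nabla u|^2$ on a ball of radius comparable to $r$ is at most $Cr^{-2}\Theta^2$ plus $Cr^{-2}$ times the mean on a somewhat larger ball. Applying this twice gives the first claim.

Now take balls centred in $B_{r/4}(y)$. On a ball of radius $s'$, subtract the solution with force $g$ and zero boundary values. By (2.3), its energy is $\lesssim s'^d\|g\|_\infty^2$. Lemma 2(a) then gives
$$E(s)\lesssim(s/s')^{d-2+4\alpha}E(s')+s'^d\|g\|_\infty^2\qquad(1\le s\le s'\le r/4).$$
The standard iteration yields $E(s)\lesssim s^{d-2+2\alpha}r^{-2\alpha}\Theta^2$. Conclude with (2.2) and Morrey's growth theorem. ∎

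## 4. The Lipschitz estimate

In this section $H=G^\varepsilon$, $X\in\mathcal X$ is arbitrary, and $(u,p)$ is the rescaled solution of §1.2. Put $m=1+\sup_y[\nabla u](y)$, which is finite.

**Lemma 4 (approximate maximum principle).** For $0<\gamma<\alpha$ there is $\Lambda\ge1$, independent of $X$ and $\varepsilon$, with the following property. Let $t\ge1$, $b\in C^\gamma(\overline G)$ and $e(y)=|\bar p(y)-b(\varepsilon y)|$. Then, with suprema taken in $\overline{G^\varepsilon}$,
$$\sup_{\delta\ge t}\frac{e}{\delta^\gamma}\le\Lambda\Big(t^{-\gamma}\sup_{t\le\delta\le\Lambda t}e+t^{-1-\gamma}m+\varepsilon^\gamma(1+\|b\|_{C^\gamma})\Big).$$

*Proof.* Suppose the inequality fails with $\Lambda=k\to\infty$. All objects below depend on $k$. Let the left side $S$ be attained at $y$. Put $r=\delta(y)$, and let $y^*\in\Gamma^\varepsilon$ be nearest to $y$.

The failure forces $r>kt$, so $r\to\infty$. Since $\varepsilon r\lesssim1$, it also gives
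$$\frac mr+r\varepsilon+(\varepsilon r)^\gamma\|b\|_{C^\gamma}\lesssim\frac{Sr^\gamma}k.\tag{4.1}$$
Along a subsequence, $(G^\varepsilon-y^*)/r$ converges to a set $H_\infty$. This is a half-space or a translated dilate of $G$. Put
$$P_k(x)=\frac{\bar p(y^*+rx)-b(\varepsilon y^*)}{Sr^\gamma}.$$
By (4.1), $|P_k|\le\operatorname{dist}(\cdot,\partial H_\infty)^\gamma+o(1)$ on compact subsets of $H_\infty$.

By Lemma 3 and (4.1), a subsequence of $P_k$ converges locally uniformly. They also show that Lemma 1(a) applies to $r^{1-\gamma}S^{-1}u(y^*+\cdot)$. The limit satisfies
$$\operatorname{div}A\nabla P=0\text{ in }H_\infty,\qquad|P|\le\operatorname{dist}(\cdot,\partial H_\infty)^\gamma,$$
and $|P(x_\infty)|=1$ at a point $x_\infty$ with $|x_\infty|=1$.

If $H_\infty$ is bounded, this contradicts the maximum principle. If it is a half-space, the boundary Hölder estimate on $B_L$ gives $|P(x_\infty)|\lesssim L^{\gamma-3\alpha}\to0$ as $L\to\infty$, again a contradiction. ∎

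**Proposition 5.** Outside $H$,
$$|u-u^0|\lesssim1,\qquad[\nabla(u-u^0)]+[p-p^0]\lesssim\delta^{-1}.\tag{L1}$$
In $H$,
$$|\bar p|\lesssim\delta^\gamma,\qquad[u]+[\nabla u]+[p-\bar p]+|\nabla\bar p|\lesssim\delta^{-\alpha/2}.\tag{L2}$$
For balls of radius $R\ge1$ centred on $\partial H$,
$$\int_{H\cap B_R}([u]+[\nabla u])\lesssim R^{d-1+\gamma}.\tag{L3}$$
In particular, Theorem B holds.

*Proof.* We first prove these bounds with an extra factor $m$.

Unit balls centred on $\Gamma^\varepsilon$ meet no grain. So (2.3) and interior regularity give $|u|\lesssim m$ on $\Gamma^\varepsilon$. By (S1), $|u-u^0|\lesssim m$ in $F^\varepsilon$. Where $\delta\ge2$, local Stokes estimates give
$$|\nabla(u-u^0)|\lesssim m/\delta,\qquad|\nabla(p-p^0)|\lesssim m/\delta^2.$$
Integrate the second bound from the ball on which the pressures are normalized, and use (2.2) near $\Gamma^\varepsilon$. This gives (L1) with the factor $m$.

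By (2.2) it follows that $|\bar p|\lesssim m\delta$ in $H$. Lemma 4 with $t=1$ and $b=0$ improves this to $|\bar p|\lesssim m\delta^\gamma$. Now apply Lemma 3 on balls of radius comparable to $\delta$, where $\Theta\lesssim m\delta^\gamma$. With (2.2) and (2.3), this gives (L2) with the factor $m$. It also shows that the mean of $[u]+[\nabla u]$ on such balls is $\lesssim m\delta^{\gamma-1}$. Summing over these balls gives (L3) with the factor $m$.

It remains to bound $m$. Take $\gamma=\alpha/2$, fix $R$ large, and let $\varepsilon\ll1/R$. If $\delta(y)\ge R$, we have shown that $[\nabla u](y)\lesssim1+mR^{-\alpha/2}$.

Suppose $\delta(y)<R$. On $B_{2R}(y)$ we have $[u]\lesssim R+m$. We also have $[p]\lesssim mR^{\alpha/2}$ in $H$, and $[p]\lesssim1+m/\delta$ outside $H$. So (2.6) gives
$$\int_{B_R(y)}|\nabla u|^2\lesssim R^{d-2}(R+m)^2+R^{d-2+\alpha}m^2+(R^{d-1}+mR^{d-2}\log R)(R+m)\lesssim R^{d-2+\alpha}m^2+C_Rm.$$
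Subtract the solution in $B_R(y)$ with the same force and zero boundary values, whose energy is at most $C_R$. Lemma 2(a) then gives $[\nabla u](y)^2\lesssim R^{-3\alpha}m^2+C_Rm$.

Combining the two cases, $m^2\le CR^{-\alpha}m^2+C_Rm$ with $C$ independent of $R$. Choosing $R$ large gives $m\lesssim1$. ∎

## 5. Green's function and fluctuations

Fix an open set $\Omega_1$ with $G\Subset\Omega_1\Subset\Omega$. Let $V$ be the Hilbert space of divergence-free fields that vanish on the grains and either lie in $H^1_0(\Omega^\varepsilon)$ (when $H=G^\varepsilon$) or have gradient in $L^2(\mathbb R^d)$ (when $H$ is a half-space). Write $a(\varphi,\psi)=\int\nabla\varphi:\nabla\psi$.

**Lemma 6.** Let $h$ be supported within a fixed distance of $y$, with $\|h\|_{L^2}\le1$. Let $\varphi\in V$ solve $a(\varphi,\psi)=\int h:\nabla\psi$ for all $\psi\in V$. Then
$$[\nabla\varphi]_*(z)\le\mathcal C_y\langle y-z\rangle^{\gamma-d}\quad\text{for all }z.$$
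Here $\mathcal C_y\ge1$ is independent of $h$, and $\sup_y\|\mathcal C_y\|_q\lesssim1$ for all $q$. When $H=G^\varepsilon$ we require $y,z\in\Omega_1^\varepsilon$.

*Proof.* For bounded $|y-z|$, use the energy estimate. Otherwise let $r=c|y-z|$ with $c$ small, and write $\mathcal D_y=\mathcal D_{\gamma/2}(X-y)$.

Let $h'$ have norm one and be supported in $B_r(z)$, and let $\varphi'$ be the corresponding solution. It has no force in $B_r(y)$. So Lemma 2(b) gives
$$\int h':\nabla\varphi=\int h:\nabla\varphi'\lesssim(\mathcal D_y\,r^{\gamma/2-d})^{1/2}.$$
This bounds $\|\nabla\varphi\|_{L^2(B_r(z))}$. Applying Lemma 2(b) at $z$ gives $[\nabla\varphi]_*(z)\lesssim(\mathcal D_y\mathcal D_z)^{1/2}r^{\gamma/2-d}$.

By covering, we may take $\mathcal C_y=C\sup_{z\in y+\mathbb Z^d}(\mathcal D_y\mathcal D_z)^{1/2}\langle y-z\rangle^{-\gamma/2}$. Bounding the supremum of high powers by their sum shows that all moments are finite. ∎

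For the rest of this section, $H=G^\varepsilon$.

**Lemma 7.** Let $X,X'\in\mathcal X$ agree outside $B_\ell(z)$, with solutions $(u,p)$ and $(u',p')$. For $y\in\Omega_1^\varepsilon$,
$$[\nabla(u'-u)]_*(y)+|\nabla(\bar p'-\bar p)(y)|\lesssim\ell^{2d+1}\,\mathcal C_y\,\delta(z)^{-\alpha/2}\langle y-z\rangle^{\gamma-d},$$
where $\mathcal C_y$ depends only on $X$. The same bound holds for $|u'-u|(y)$ if $y\in\Gamma^\varepsilon$.

*Proof.* Primes refer to $X'$. With $\varphi$ as in Lemma 6 and $g=\varepsilon f(\varepsilon\cdot)$, the three weak formulations give
$$\int h:\nabla(\mathcal Ru'-u)=a(\varphi,\mathcal Ru'-u')+a(\varphi-\mathcal R'\varphi,u')+\int g\cdot(\mathcal R'\varphi-\varphi).$$
The fields $\mathcal Ru'-u'$ and $\mathcal R'\varphi-\varphi$ are supported in the balls $B^\zeta$ with $\zeta\in Z\triangle Z'$. Use (L2), (2.3) and Lemma 6, and take the supremum over $h$. This gives
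$$[\nabla(u'-u)]_*(y)\lesssim\mathcal C_y\sum_{\zeta\in Z\triangle Z'}\delta(\zeta)^{-\alpha/2}\langle y-\zeta\rangle^{\gamma-d}.$$

The other two quantities obey the same bound. If no such $\zeta$ lies within a fixed distance of $y$, apply (2.2), (2.3) and interior regularity to $u'-u$. If one does, apply Proposition 5 to each solution separately.

Finally, the sum has $O(\ell^d)$ terms. Each is at most $C\ell^{d+1}$ times its value at $\zeta=z$. ∎

Set $\kappa=\alpha/4$.

**Proposition 8.** (a) For deterministic $k\in L^2(\Gamma^\varepsilon)^d$,
$$\Big\|\int_{\Gamma^\varepsilon}k\cdot(u-\mathbb Eu)\Big\|_q\lesssim\|k\|_{L^2(\Gamma^\varepsilon)}.$$

(b) For $y\in G^\varepsilon$ with $\delta(y)\le c/\varepsilon$, we have $\|\bar p(y)-\mathbb E\bar p(y)\|_q\lesssim\delta(y)^{-\kappa}$.

*Proof.* (a) Use (SG), Minkowski's inequality and Lemma 7 with $\gamma=\frac14$. The square of the left side is bounded by a constant times
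$$\int_{\mathbb R^d}\Big(\int_{\Gamma^\varepsilon}|k(y)|\langle y-z\rangle^{\frac14-d}dy\Big)^2dz\lesssim\iint_{\Gamma^\varepsilon\times\Gamma^\varepsilon}|k(y)||k(y')|\langle y-y'\rangle^{\frac12-d}.$$
The last kernel has uniformly bounded integral over the $(d-1)$-dimensional surface $\Gamma^\varepsilon$. Schur's test concludes.

(b) Let $t=\delta(y)$, and let $y^+\in F^\varepsilon$ be the reflection of $y$ through its nearest point on $\Gamma^\varepsilon$. By (L1), $\bar p(y^+)$ is within $C/t$ of a deterministic number. So it suffices to treat $Y=\bar p(y)-\bar p(y^+)$.

Apply the potential estimate [GT, Lemma 7.16] on $B_{3t}(y)$ to $\bar p'-\bar p$. With Lemma 7, this gives $\|\operatorname{osc}_{B_\ell(z)}Y\|_q\lesssim\ell^{2d+1}\delta(z)^{-\alpha/2}J(z)$, where
$$J(z)=\int_{B_{3t}(y)}\big(|x-y|^{1-d}+|x-y^+|^{1-d}\big)\langle x-z\rangle^{\gamma-d}dx.$$
For $|z-y|\le6t$ we have $J(z)\lesssim t^\gamma(\langle z-y\rangle^{1-d}+\langle z-y^+\rangle^{1-d})$. Otherwise $J(z)\lesssim t|z-y|^{\gamma-d}$.

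Now $\delta\gtrsim t$ within distance $t/2$ of $y$ or $y^+$, and $\int_{B_r(y)}\delta^{-\alpha}\lesssim r^{d-\alpha}$ for $r\ge t$. Hence $\int\delta^{-\alpha}J^2\lesssim t^{2\gamma-\alpha}\log(2t)$. Take $\gamma=\alpha/8$ and apply (SG). ∎

## 6. The flat boundary layer

Let $|\nu|=1$, $\tau\in\nu^\perp$ with $|\tau|\lesssim1$, and $H=H_\nu=\{y\cdot\nu<0\}$.

**Proposition 9.** For each $X\in\mathcal X$ there is a unique solution $(v,\pi)$ in $\mathbb R^d$, without force, that satisfies (L1)–(L3) with $u^0=(y\cdot\nu)_+\tau$ and $p^0=0$. The constants are uniform in $X$ and $\nu$. The solution is linear in $\tau$, measurable in $X$, and stationary under translations in $\nu^\perp$. Moreover:

(a) $M(\nu)\tau:=\mathbb Ev(0)$ defines a symmetric positive definite map of $\nu^\perp$.

(b) There is $N(\nu)\in\nu^\perp$ such that $|\mathbb E\bar\pi(y)-N(\nu)\cdot\tau|\lesssim\delta(y)^{-\kappa}$ in $H_\nu$.

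*Proof.* **Uniqueness.** By (2.6), the difference of two solutions has energy $O(R^{d-2+2\alpha})$ in $B_R$. Lemma 2(a), with $R\to\infty$, shows that it vanishes. Then (L1) fixes the pressure.

**Existence.** Choose a model geometry in which $G$ coincides with $\{x_d<0\}$ in $B_1\Subset\Omega$. Let $\psi=\chi x_d^2/2$, where $\chi\in C_c^\infty(B_1)$ equals $1$ near $0$. Put
$$u_0=(\partial_d\psi)e_1-(\partial_1\psi)e_d,\qquad p_0=0,\qquad f=-\Delta u_0.$$
Near $0$ we have $u_0=x_de_1$ and $f=0$. For $|\tau|=1$, apply an orthogonal map taking $(e_1,e_d)$ to $(\tau,\nu)$. This changes none of the constants above.

By Proposition 5, the rescaled solutions have locally weak limits as $\varepsilon\to0$, and these satisfy (L1)–(L3). Uniqueness gives convergence of the whole family, and hence measurability. It also gives linearity and stationarity. Proposition 8(b) passes to the limit:
$$\|\bar\pi(y)-\mathbb E\bar\pi(y)\|_2\lesssim\delta(y)^{-\kappa}\quad\text{in }H_\nu.\tag{6.1}$$

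**(a)** The field $\mathbb Ev$ is divergence free and depends only on $s=y\cdot\nu$. So $\mathbb Ev\cdot\nu$ is constant, and it is zero by (L2).

Put $w_\tau=v-s_+\tau$. For test fields $\psi$ vanishing on the grains,
$$a(w_\tau,\psi)-\int\pi\operatorname{div}\psi=\int_{\partial H_\nu}\tau\cdot\psi.$$
Take $\psi=\chi(\cdot/R)w_{\tau'}$, where $\chi$ is the product of a tangential and a normal cutoff, each equal to $1$ near $0$. By (L1)–(L3), the terms containing $\nabla\chi$ are $O(R^{d-2+2\gamma})$. Take expectations, divide by $R^{d-1}$, and let $R\to\infty$, first with $\tau'=\tau$. This gives
$$\tau\cdot M(\nu)\tau'=\int_{\mathbb R}\mathbb E[\nabla w_\tau:\nabla w_{\tau'}]\,ds.$$
If the right side vanishes for $\tau'=\tau$, then $v=s_+\tau$ almost surely. Since $v$ is smooth across $\partial H_\nu$, this forces $\tau=0$.

**(b)** We use a Saint-Venant estimate. Put $\Pi(s)=\mathbb E\bar\pi(s\nu)$. For large $t$, let $\psi(s)$ equal $1$ on $[-3t,-t/2]$, with support in $[-4t,-t/4]$ and $|\psi'|\lesssim1/t$. Average (2.5) in the tangential directions and in probability. Since $\mathbb Ev\cdot\nu=0$,
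$$\int\mathbb E|\nabla(\psi v)|^2ds=\int\mathbb E\big[\psi'^2|v|^2+2\psi'(\pi-\Pi)\,\psi v\cdot\nu\big]ds.$$
Absorb $\psi v$ by (2.3), and use (L2) and (6.1). The left side is then $\lesssim t^{-1-2\kappa}$.

By (2.2) and Cauchy–Schwarz, $\int_{-2t}^{-t}|\Pi'|\lesssim t^{-\kappa}$. Summing over dyadic $t$ shows that $\Pi(-\infty)$ exists, with the stated rate. It is linear in $\tau$, which defines $N(\nu)$. ∎

## 7. Bending and tilting the interface

Keep $(v,\pi)$, $Z$ and $\delta$ as in Section 6.

**Lemma 10.** Let $R$ be large. Let $(u',p')$ be a random solution in $B_{3R}$ for another bed, with grain centres $Z'\subset X$ and force $g=O(R^{-2})$. Assume that:

1. In $B_{2R}$, the pair $(u',p')$ satisfies the same bounds (L1)–(L3) as $(v,\pi)$, up to constants.
2. Every $\zeta\in(Z\triangle Z')\cap B_{2R}$ satisfies $|\zeta\cdot\nu+2|\lesssim\langle\zeta\rangle/R$.

Then, for $0\le s\le1$ and $2\le t\le R/4$,
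$$\mathbb E|u'-v|(s\nu)\lesssim R^{\gamma-1},\qquad\mathbb E|\bar p'-\bar\pi|(-t\nu)\lesssim t^{-1}+t^2R^{\gamma-1}.\tag{7.1}$$

*Proof.* Put $w=u'-v$. Fix $|y|\le R/4$, and define
$$\Sigma_y=\sum_{\zeta\in(Z\triangle Z')\cap B_{2R}}\langle\zeta-y\rangle^{\gamma-d}.$$
The defects $\zeta$ lie in a slab of bounded width, so $\Sigma_y\lesssim1$. By stationarity, the expected number of points of $X$ in a set is a constant times its volume. Assumption 2 therefore gives
$$\mathbb E\Sigma_y\lesssim\int_{\nu^\perp\cap B_{2R}}\frac{\langle z\rangle}R\langle z-y\rangle^{\gamma-d}dz\lesssim\langle y\rangle R^{\gamma-1}.\tag{7.2}$$

*Step 1: the Green's function on an annulus.* Let $\varphi$ be as in Lemma 6 for $H_\nu$, with pressure $\varpi$. Put $\omega=\mathcal C_yR^{\gamma-d}$. Then $[\nabla\varphi]_*\lesssim\omega$ on $B_{2R}\setminus B_{R/3}$.

On a slightly smaller annulus, interior regularity gives $|\nabla\varpi|\lesssim\omega/\delta$ at heights $z\cdot\nu\ge2$. We integrate these bounds along paths in the annulus, using (2.2) and (2.3) in and near the bed. For a suitable additive constant in $\varpi$, we obtain on $B_R\setminus B_{R/2}$
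$$\begin{aligned}&[\varphi]\lesssim\omega\delta,&&[\varpi]\lesssim\omega\log R&&\text{outside }H_\nu,\\&[\varphi]\lesssim\omega,&&[\varpi]\lesssim\omega(\delta+\log R)&&\text{in }H_\nu.\end{aligned}\tag{7.3}$$

*Step 2: reciprocity.* Let $\chi\in C_c^\infty(B_R)$ equal $1$ on $B_{1+R/2}$, with $|\nabla\chi|\lesssim1/R$. Test the equation of $\varphi$ with $\chi(\mathcal Ru'-v)$, that of $u'$ with $\chi\mathcal R'\varphi$, and that of $v$ with $\chi\varphi$. Combining the three identities gives
$$\int h:\nabla w=\int\Big(w\cdot(\nabla\varphi\,\nabla\chi)-\varphi\cdot(\nabla w\,\nabla\chi)+\big((p'-\pi)\varphi-\varpi w\big)\cdot\nabla\chi+\chi g\cdot\varphi\Big)+\mathrm{Err}.$$
Here $\mathrm{Err}$ comes from replacing $\mathcal Ru'$ by $u'$ and $\mathcal R'\varphi$ by $\varphi$. It involves only the defect balls $B^\zeta$. On these, $\|u'\|_{H^1}+\|p'\|_{L^2}\lesssim1$ by assumption 1. Lemma 6, (2.3) and (7.3) then give $|\mathrm{Err}|\lesssim\mathcal C_y\Sigma_y$.

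Outside $H_\nu$ we have $[w]\lesssim1$ and $[\nabla w]+[p'-\pi]\lesssim1/\delta$. By (7.3), the terms containing $\nabla\chi$ contribute $O(\omega R^{d-1}\log R)$ there.

In $H_\nu\cap B_R$ we have $[p'-\pi]\lesssim R^\gamma$ and $\int([w]+[\nabla w])\lesssim R^{d-1+\gamma}$. The same terms contribute $O(\omega R^{d-1+\gamma})$ there.

Since $\varphi$ vanishes on a fixed fraction of $B_R$, the $L^1$ Poincaré inequality bounds the force term by $CR^{-1}\int_{B_R}|\nabla\varphi|\lesssim\mathcal C_yR^{\gamma-1}$. Taking the supremum over $h$,
$$[\nabla w]_*(y)\lesssim\mathcal C_y\big(R^{2\gamma-1}+\Sigma_y\big).$$

*Step 3: conclusion.* The same bound holds for $|\nabla(\bar p'-\bar\pi)(y)|$. If no defect is near $y$, this follows from (2.2). If one is, then $\Sigma_y\gtrsim1$ while both gradients are bounded.

Since $\Sigma_y\lesssim1$ and $\mathcal C_y$ has all moments, Hölder's inequality gives $\mathbb E[\mathcal C_y\Sigma_y]\lesssim(\mathbb E\Sigma_y)^{1-\gamma}$. Using (7.2) and renaming $\gamma$,
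$$\mathbb E[\nabla w]_*(y)+\mathbb E|\nabla(\bar p'-\bar\pi)(y)|\lesssim\langle y\rangle R^{\gamma-1}.$$

The two beds share a grain within bounded distance of $0$, and neither has a grain meeting $B_1(s\nu)$. Poincaré's inequality and interior regularity give the first bound in (7.1). For the second, integrate along the segment from $t\nu$ to $-t\nu$. At $t\nu$ both pressures are $O(1/t)$ by (L1). ∎

**Tilting.** Let $|\nu'-\nu|=1/R$, and let $\tau'$ be the projection of $\tau$ onto $\nu'^\perp$. Inside $B_{2R}$, the two planes are at bounded distance. The two shear profiles differ by $O(1)$, and away from the planes their gradients differ by $O(1/R)$. So the boundary layer for $(\nu',\tau')$ satisfies the hypotheses of Lemma 10.

Extend $M(\nu)$ by $M(\nu)\nu=0$. Then (7.1) with $t=R^{1/4}$, together with Proposition 9(b), gives
$$|M(\nu)-M(\nu')|\lesssim|\nu-\nu'|^{1-\gamma},\qquad|N(\nu)-N(\nu')|\lesssim|\nu-\nu'|^{\kappa/4}.\tag{7.4}$$
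In particular, $M(\nu)$ is uniformly positive definite on $\nu^\perp$.

**Bending.** Fix $x\in\Gamma$ and move the origin to $x/\varepsilon$, which preserves $\mathbb P$. Take
$$\nu=\nu(x),\qquad\tau=\tau_0(x),\qquad R=\varepsilon^{-1/2},\qquad(u',p')=(u,\,p-p_0(x)).$$
The force is $O(R^{-2})$. In $B_{2R}$, the signed distance to $\Gamma^\varepsilon$ is $y\cdot\nu+O(\varepsilon|y|^2)$. This gives assumption 2, and shows that the two interfaces are at bounded distance there.

By Taylor's formula, $|u^0-(y\cdot\nu)_+\tau|\lesssim1$ in $B_{2R}$, and $|\nabla u^0-\tau\otimes\nu|+|p^0-p_0(x)|\lesssim1/R$ in its free part. So Proposition 5 gives assumption 1.

Lemma 10 and Proposition 9 now yield, in the original coordinates and uniformly in $x\in\Gamma$,
$$|\mathbb Eu_\varepsilon(x)-\varepsilon M(\nu)\tau_0(x)|\lesssim\varepsilon^{3/2-\gamma},\tag{7.5}$$
$$\big|\mathbb E\bar p(x/\varepsilon-t\nu)-p_0(x)-N(\nu)\cdot\tau_0(x)\big|\lesssim t^{-\kappa}+t^2\varepsilon^{1/2-\gamma}\qquad(2\le t\le\varepsilon^{-1/2}/4).\tag{7.6}$$

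## 8. Proof of Theorem A

### Fluctuations

The field $w=u_\varepsilon-\mathbb Eu_\varepsilon$ solves the homogeneous Stokes system in $F$ and vanishes on $\partial\Omega$. By (S2) and regularity at $\partial\Omega$, each component of $w(x)$ equals $\int_\Gamma k_x\cdot w$ for a deterministic $k_x$ with
$$\|k_x\|_{L^2(\Gamma)}\lesssim\operatorname{dist}(x,\Gamma)^{-(d-1)/2}.$$
Rescaling Proposition 8(a) gives $\|w(x)\|_q\lesssim\varepsilon^{(d+1)/2}\|k_x\|_{L^2(\Gamma)}$. Also $|w|\lesssim\varepsilon$ by Theorem B. This proves the upper bound in (ii). Integrating over $F$,
$$\big\|\,\|u_\varepsilon-\mathbb Eu_\varepsilon\|_{L^2(F)}\big\|_q\lesssim\varepsilon^{3/2}|\log\varepsilon|^{1/2}.\tag{8.1}$$

### The slip law

Let $u_1$ solve the homogeneous Stokes system in $F$, with $u_1=M(\nu)\tau_0$ on $\Gamma$ and $u_1=0$ on $\partial\Omega$. These data are tangential, and by (7.4) they lie in $C^{3/4}\subset H^{1/2}$. So $u_1\in H^1(F)$. By (7.5) and (S1),
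$$\|\mathbb Eu_\varepsilon-u_0-\varepsilon u_1\|_{L^\infty(F)}\lesssim\varepsilon^{3/2-\gamma}.\tag{8.2}$$

Consider divergence-free fields in $H^1(F)$ that vanish on $\partial\Omega$ and are tangential on $\Gamma$. On this space define
$$\mathcal B(w,\psi)=2\int_FD(w):D(\psi)+\frac1\varepsilon\int_\Gamma M(\nu)^{-1}w\cdot\psi.$$
The effective problem reads $\mathcal B(u^{\rm BJ}_\varepsilon,\psi)=\int f\cdot\psi$. It is well posed by Korn's inequality.

We also have $2\int D(u_0):D(\psi)+\int_\Gamma\tau_0\cdot\psi=\int f\cdot\psi$. So $e=u^{\rm BJ}_\varepsilon-u_0-\varepsilon u_1$ satisfies
$$\mathcal B(e,\psi)=-2\varepsilon\int_FD(u_1):D(\psi).$$
Taking $\psi=e$ gives $\mathcal B(e,e)\lesssim\varepsilon^2$, hence $\|e\|_{L^2(\Gamma)}\lesssim\varepsilon^{3/2}$. By (S2), $\|e\|_{L^2(F)}\lesssim\varepsilon^{3/2}$. Together with (8.1) and (8.2), this proves (i).

### Optimality

Let $v_x$ be the boundary layer for $(\nu(x),\tau_0(x))$, and write $\operatorname{Var}Y=\mathbb E|Y-\mathbb EY|^2$. For deterministic $V$ we have $\mathbb E\|u_\varepsilon-V\|_{L^2(F)}^2\ge\int_F\operatorname{Var}u_\varepsilon$. Restrict this integral to distance at most $\varepsilon$ from $\Gamma$. By (7.1), (L1) and Fatou's lemma,
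$$\liminf_{\varepsilon\to0}\varepsilon^{-3}\int_F\operatorname{Var}u_\varepsilon\ge\int_\Gamma\int_0^1\operatorname{Var}v_x(s\nu(x))\,ds\,dx.$$

Suppose the inner integral vanishes at $x$. By stationarity, almost surely $v_x$ depends only on $y\cdot\nu$ in the slab $\{0<y\cdot\nu<1\}$. Now $v_x$ is real analytic in the complement of the grains, which is connected. So its tangential derivatives vanish everywhere.

Then $v_x$ vanishes on a slab through a grain, and hence identically. By (L1), this forces $\tau_0(x)=0$. Thus the right side is positive when $\tau_0\not\equiv0$, which completes (ii).

### Darcy's law and the pressure jump

By (7.4), $p_0+N(\nu)\cdot\tau_0$ has an extension $b\in C^{\kappa/4}(\overline G)$. Let $\Lambda$ be the constant of Lemma 4 for the exponent $\beta=\kappa/16$, and put $t=\varepsilon^{-1/8}$. By (7.6) and Proposition 8(b),
$$\|\bar p(y)-b(\varepsilon y)\|_q\lesssim\varepsilon^{2\beta}\qquad\text{for }y\in G^\varepsilon\text{ with }t\le\delta(y)\le\Lambda t.$$

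Cover this layer by an $\varepsilon$-net with $O(\varepsilon^{-2d})$ points, and recall that $|\nabla\bar p|\lesssim1$. A union bound with $q$ large shows that, with probability tending to one, $|\bar p-b(\varepsilon\cdot)|\le\varepsilon^\beta$ on the whole layer. On this event, Lemma 4 gives
$$|\bar p(y)-b(\varepsilon y)|\lesssim(\varepsilon\delta(y))^\beta\qquad\text{for }y\in G^\varepsilon\text{ with }\delta(y)\ge t.\tag{8.3}$$

Take any sequence $\varepsilon_k\to0$. By (3.2) and Borel–Cantelli, it has a subsequence along which, almost surely, (8.3) eventually holds and $(X,1/\varepsilon_k)$ is typical. Fix such an $X$.

By (8.3) and Lemma 3, the pair $(u/\varepsilon,p/\varepsilon)$ satisfies the hypotheses of Lemma 1 on every $O\Subset G$, with $r_k=1/\varepsilon_k$ and $g=f$. Along further subsequences,
$$p_\varepsilon\to P,\qquad\varepsilon^{-2}u_\varepsilon\rightharpoonup K(f-\nabla P)\qquad\text{in }L^2_{\rm loc}(G),$$
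and $\operatorname{div}K(f-\nabla P)=0$. By (8.3), $|P-b|\lesssim\operatorname{dist}(\cdot,\Gamma)^\beta$. The maximum principle gives $P=p_D$, so the limit does not depend on the further subsequence.

Finally, (8.3) and (L2) show that $[p]\lesssim1$ where $\delta\ge t$. The remaining layer contributes $O(\varepsilon t^{1+2\gamma})=o(1)$ to $\|p_\varepsilon\|^2_{L^2(G)}$. Hence $p_\varepsilon\to p_D$ in $L^2(G)$.

Every sequence thus has a subsequence converging almost surely, which gives convergence in probability. This proves (iii) and completes the proof of Theorem A. ∎
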